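\documentclass[oneside,a4paper,english]{smfart}
\usepackage[textheight=21cm, textwidth=13cm]{geometry}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theoremain}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}

\title[Quantitative weak mixing for smooth surface flows]{Twisted Birkhoff sums for smooth area-preserving flows: H\"older spectrum and quantitative weak mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove quantitative weak mixing for typical smooth area-preserving flows with nondegenerate fixed points on closed surfaces. On every minimal component, the spectral measures of $C^1$ observables are locally H\"older away from the origin, and Ces\`aro averages of correlations decay at least like a power of $\log\tau$. In genus at least two, after almost every time change in a finite-dimensional smooth family, the spectral measures are uniformly H\"older and the decay is polynomial. The results cover both the minimal flows, which are not mixing, and the mixing flows with saddle loops. For these flows, twisted Birkhoff sums are not governed by a finite-dimensional cocycle. We replace the twisted cocycle by a scale of weak norms, which turns an obstruction to eigenfunctions at one scale into a definite multiplicative gain. In the appendix we show that a logarithmic rate is the best possible in genus one.
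\end{abstract}

\section{Introduction}

Smooth area-preserving flows on surfaces, also called locally Hamiltonian flows, are one of the main sources of interval exchange transformations (IETs). When the fixed points are nondegenerate, each minimal component of a typical flow is a special flow over an IET, under a roof with logarithmic singularities.

The qualitative theory of these flows is well developed; see the survey \cite{Ulc22}. Typical minimal flows are weakly mixing \cite{FL03,Ulc09} and not mixing \cite{Ulc11}, and their spectrum is singular \cite{CFKU,FKU}. When the singularities are asymmetric, which is caused by saddle loops, minimal components are typically mixing \cite{SK92,Ulc07,Rav17}. Ravotti \cite{Rav17} proved a logarithmic rate of mixing in that case. For lower bounds on mixing rates of surface flows, see \cite{LL26}.

For piecewise constant roofs, that is, for translation flows and IETs, much more is known about weak mixing. The theorem of Avila and Forni \cite{AF07} was made quantitative by Bufetov and Solomyak \cite{BS18,BS21}, by Forni \cite{For22}, and by Avila, Forni and Safaee \cite{AFS23}. The typical rate is polynomial in higher genus, and it is logarithmic for IETs of rotation type. These results rest on the twisted cocycle \cite{BS20,For22}, whose Lyapunov spectrum and invariant structures are studied by Rajabzadeh and Safaee \cite{RS23,RS25}.

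The twisted cocycle is finite-dimensional because a piecewise constant roof gives the same phase to all points of a floor in a Rokhlin tower. For a smooth flow, the phase varies along each floor by an amount that does not decrease under renormalization, and it is unbounded near the saddles. To our knowledge, no rate of weak mixing was known for typical minimal flows. Nor was a power rate or a H\"older estimate known for typical flows with saddle loops.

In this paper we obtain such estimates. We write $\sigma_f$ for the spectral measure of $f$. The words ``almost every flow'' refer, as usual, to a full measure condition on the periods of the defining closed form (Subsection \ref{sub:smooth}).

\begin{theoremain}
For almost every locally Hamiltonian flow on a closed surface $M$ whose set of fixed points is nonempty and nondegenerate, the following holds on each minimal component $M'$.
\begin{enumerate}
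\item There are $C,a,b>0$ such that, for every $f\in C^1(M)$ of zero mean on $M'$, every $\xi\in\R$ and $0<r\le 1/2$,
\begin{equation}\label{eq:main1}
\sigma_f([\xi-r,\xi+r])\le C\|f\|_{C^1}^2\,\min\big\{r^{\,a\min(1,\xi^4)},\ |\log r|^{-b}\big\}.
\end{equation}
\item Suppose that $M'$ has genus $g\ge2$, and let $X$ generate the flow. There are smooth closed $1$-forms $\zeta_1,\dots,\zeta_{2g}$ with the following property. For Lebesgue almost every small $h\in\R^{2g}$, the locally Hamiltonian flow generated by
\begin{equation}\label{eq:timechange}
X_h=\frac{X}{1+\sum_i h_i\zeta_i(X)}
\end{equation}
satisfies, for some $C,a>0$ and all $f,\xi,r$ as above,
\begin{equation}\label{eq:main2}
\sigma_f([\xi-r,\xi+r])\le C\|f\|_{C^1}^2\, r^{a}.
\end{equation}
\end{enumerate}
\end{theoremain}

In (2), means and spectral measures are taken with respect to the area form preserved by $X_h$.

\begin{corollary}
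Let $f\in C^1(M)$ have zero mean on $M'$, let $f'\in L^2(M')$ and $\tau\ge2$. The flow $\Phi$ satisfies
\[
\frac1\tau\int_0^\tau|\langle f\circ\Phi_s,f'\rangle|^2\,ds\le C\|f\|_{C^1}^2\|f'\|_{L^2}^2\cdot
\begin{cases}(\log\tau)^{-b}&\text{in case (1),}\\ \tau^{-a}&\text{in case (2).}\end{cases}
\]
The maximal spectral type on functions of zero mean vanishes on sets of Hausdorff dimension zero in case (1), and on sets of Hausdorff dimension less than $a$ in case (2).
\end{corollary}

In particular, the singular spectrum of typical minimal flows has no zero-dimensional part. The assumption $g\ge2$ in (2) is necessary, since in genus one no rate better than a power of $\log\tau$ can hold (Proposition \ref{prop:torus}). The dependence on the genus is therefore the same as the one found for IETs in \cite{AFS23}. We do not decide whether the time change in (2) can be omitted for a given flow, and we do not try to optimize the exponents.

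Let us describe the proof. The mass of $\sigma_f$ near $\xi$ is measured by the correlation of $f$ with an almost eigenfunction $v$ of the weighted operator $v\mapsto e^{-2\pi i\xi\varphi}\,v\circ T$, where $T$ is the IET and $\varphi$ the roof. We attach to $v$ an increasing sequence of weak norms $\cE_n(v)\le\|v\|^2$, where $\cE_n$ sees $v$ down to scale $2^{-n}$. They play the role that the Hodge norm plays in \cite{For22}. The main point, Proposition \ref{prop:growth}, is that $\cE_{n+1}\ge(1+c)\cE_n$ whenever the eigenvalue equation is incompatible with $v$ being constant on intervals of length $2^{-n}$. No regularity of $v$ is needed. Such an incompatibility has two sources.
\begin{enumerate}
\item \emph{Shear.} The Birkhoff sums of $\xi\varphi$ are not constant on small intervals. This is the mechanism behind the qualitative results in \cite{SK92,FL03,Ulc09}. We need it near \emph{every} point, because the mass of $v$ may concentrate. It gives a uniform gain unless $\xi$ is small.
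\item \emph{Closed loops.} For small $\xi$, the phases of the Rauzy--Veech towers follow an orbit of the toral cocycle, shifted by an arbitrary sequence. There is a gain whenever this orbit is away from the origin, as in Veech's criterion \cite{Vee84}. A version of the Erd\H{o}s--Kahane argument of \cite{BS18,BS21} shows that this happens with positive frequency.
\end{enumerate}

\section{Preliminaries}

We write $e(x)=\exp(2\pi i x)$. The letters $C$ and $c$ denote positive constants whose values may change.

\subsection{IETs and special flows}\label{sub:special}

Let $\pi$ be an irreducible permutation on an alphabet $\mathcal A$ of $d\ge2$ letters, and let $g$ be its genus. Let $T=T_{\lambda,\pi}$ be the corresponding right-continuous IET of $I=[0,1)$. Denote by $S$ the set of the $d-1$ interior endpoints of the exchanged intervals $I_\alpha$, and put $\rho(x)=\operatorname{dist}(x,S)$.

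A \emph{logarithmic roof} is a $C^1$ function $\varphi$ on $I\setminus S$ with $\inf\varphi>0$ and
\begin{equation}\label{eq:roof}
\varphi'(x)=\sum_{u\in S}\Big(\frac{C_u^-}{u-x}\one_{x<u}-\frac{C_u^+}{x-u}\one_{x>u}\Big)+O\big(\rho(x)^{-1/2}\big),
\end{equation}
where the constants $C_u^\pm\ge0$ are not all zero. In particular $\varphi\le C(1+|\log\rho|)$. The \emph{asymmetry} of $\varphi$ is $A=\sum_u(C_u^--C_u^+)$. We write $\varphi^{(m)}$, $m\in\Z$, for the Birkhoff sums, so that $\varphi^{(m+m')}=\varphi^{(m)}+\varphi^{(m')}\circ T^m$.

A vector $h\in\R^{\mathcal A}$ is identified with the function equal to $h_\alpha$ on $I_\alpha$. The $2g$-dimensional subspace $H(\pi)\subset\R^{\mathcal A}$ consists of the vectors given by the periods of absolute cohomology classes along the return loops \cite{Vee82,Vee84}.

The special flow $\Phi$ moves upward at unit speed in $I^\varphi=\{(x,y):0\le y<\varphi(x)\}$, with $(x,\varphi(x))$ identified with $(Tx,0)$. It preserves Lebesgue measure. Fix $p\ge1$. For $f$ continuous along orbits and $C^1$ over each $I_\alpha$, put
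\[
\|f\|_*=\sup|f|+\sup|\partial_yf|+\sup\rho(x)^p|\partial_xf|.
\]

\subsection{Locally Hamiltonian flows}\label{sub:smooth}

Let $\omega$ be a smooth area form on $M$, and let $\eta$ be a smooth closed $1$-form with nondegenerate zeros. The equation $\iota_X\omega=\eta$ defines a locally Hamiltonian vector field $X$. A property holds for \emph{almost every} flow if it holds whenever the relative periods of $\eta$ lie outside a Lebesgue null set. No condition is imposed on $\omega$.

We use the following standard representation \cite{CF11,Rav17,Ulc22}. Almost every flow with at least one fixed point decomposes $M$ into periodic and minimal components. Each minimal component $M'$ is a special flow over an IET of the same genus, under a logarithmic roof. The lengths of the IET are periods of $\eta$, and a full measure set of IETs corresponds to a full measure set of flows. We take the transversal $I$ with endpoints on outgoing separatrices, so that the roof is regular at the two ends of $I$.

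By Gronwall's inequality, the derivative of the flow at times $y\le\varphi(x)$ is at most $Ce^{Cy}\le C\rho(x)^{-p}$ for some $p$. Hence $\|f\|_*\le C\|f\|_{C^1}$ for $f\in C^1(M)$.

Choose closed forms $\zeta_1,\dots,\zeta_{2g}$, supported in the interior of $M'$ and away from $I$, whose periods along the return loops form a basis of $H(\pi)$. Put $\zeta_h=\sum h_i\zeta_i$. For small $h$, the field $X_h$ of \eqref{eq:timechange} is locally Hamiltonian for the same $\eta$ and the area form $(1+\zeta_h(X))\omega$. Its return time to $I$ is $\varphi+\int\zeta_h$. In other words, \emph{the time change \eqref{eq:timechange} adds to the roof an arbitrary small vector of $H(\pi)$.}

\subsection{Rauzy--Veech renormalization}\label{sub:RV}

For an integer $t\ge1$ we always write $K=2^t$. Let $I^{(t)}=[0,\ell_t)$ be the last interval of the Rauzy--Veech induction with $\ell_t\ge1/K$. Let $I^{(t)}_\alpha$ be its exchanged subintervals and $q_\alpha=q^{(t)}_\alpha$ their return times. The Rauzy--Veech matrix $B_t$ is defined by $(B_th)_\alpha=h^{(q_\alpha)}(x)$ for $x\in I^{(t)}_\alpha$.

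Given $\theta<1$ and $\delta\in(0,1)$, we call $t$ \emph{$\delta$-regular} if the following hold.
\begin{itemize}
\item[(R1)] Among at most $\delta K$ consecutive points of an orbit of $T$, at most one satisfies $\rho<\delta/K$.
\item[(R2)] For every $x\in I$, every interval $J\subset I$ and every $m\le K$,
\[
\big|\#\{0\le i<m:T^ix\in J\}-m|J|\big|\le\delta^{-1}(1+K|J|)^\theta .
\]
\item[(R3)] $\delta/K\le|I^{(t)}_\alpha|\le1/(\delta K)$ for all $\alpha$.
\end{itemize}
By (R2), a segment of $cK$ consecutive points visits every interval of length $R/K$, provided $R$ is large in terms of $c$, $\delta$ and $\theta$. By (R3), $q_\alpha\le K/\delta$. If $t<t'$ are both $\delta$-regular, the transpose of the nonnegative integer matrix $B_{t'}B_t^{-1}$ sends the lengths at time $t'$ to those at time $t$. Therefore
\begin{equation}\label{eq:matrix}
\text{all entries of }B_{t'}B_t^{-1}\text{ are at most }\delta^{-2}2^{t'-t}.
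\end{equation}

\begin{proposition}\label{prop:regular}
There is $\theta\in(0,1)$ such that the following holds for almost every $\lambda$.
\begin{enumerate}
\item For every $\nu>0$ there is $\delta$ such that the $\delta$-regular integers have lower density greater than $1-\nu$.
\item If $g\ge2$, there is $\chi=\chi(\pi)>0$ such that, for every $\delta$ and all large $\delta$-regular $t$, the two largest singular values of $B_t|_{H(\pi)}$ have product at least $2^{(1+\chi)t}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider Veech's space of zippered rectangles of area one, with the Teichm\"uller flow $g_s$ and its finite absolutely continuous invariant measure \cite{Vee82}. For almost every surface $Y$, the horizontal flow has a power saving in the ergodic theorem. More precisely, for Lipschitz $f$, the integral over any regular horizontal segment of length $R\ge1$ is $R\int f+O_Y(\|f\|_{\mathrm{Lip}}R^{1-\beta})$, where $\beta>0$ depends only on the stratum \cite{For02,AF08}. In genus one this is classical. Apply this to Lipschitz approximations, from above and below, of thin flow boxes. We obtain $\theta<1$ and $D(Y)<\infty$ such that
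\begin{equation}\label{eq:cross}
\big|\#(V\cap W)-|V||W|\big|\le D(Y)(1+|W|)^\theta
\end{equation}
for all regular vertical segments $V$ with $|V|\le1$ and all regular horizontal segments $W$.

Let $\Theta_0(Y)$ be the maximum of $D(Y)$, the inverse length of the shortest saddle connection, and the lengths of the base intervals together with their inverses. Then $\Theta(Y)=\sup_{0\le s\le1}\Theta_0(g_sY)$ is finite almost everywhere. Apply Birkhoff's theorem to the sublevel sets of $\Theta$. For almost every $\lambda$ and almost every suspension $Y$ of $T$, the surface $Y_t=g_{t\log2}Y$ satisfies $\Theta_0(Y_t)\le L$ on a set of $t$ whose lower density tends to $1$ as $L\to\infty$. We check that large $t$ in this set are $\delta$-regular for some $\delta=\delta(L,Y)$.

Condition (R3) is immediate. For (R2), the orbit segment is the trace on $I$ of a vertical segment $V\subset Y$ of length at most $CK$. By right-continuity we may assume that $V$ is regular. On $Y_t$ it has bounded length, while $J$ has length $K|J|$. By \eqref{eq:cross}, the number of visits is $|V||J|+O((1+K|J|)^\theta)$. Taking $J=I$ gives $m=|V|+O(K^\theta)$. Since $K^\theta|J|\le(K|J|)^\theta$, we get (R2).

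For (R1), suppose that $x$ and $T^mx$ are both within $\delta/K$ of $S$, with $1\le m\le\delta K$. As $T$ has no connections, $m$ must be large when $t$ is large. Each point of $S$ lies at bounded vertical distance below a singular point. We thus obtain a path between singular points with nonzero vertical holonomy, whose length on $Y_t$ is $O(\delta+1/K)$. This is impossible for small $\delta$.

At regular times $\|B_t\|$ is comparable to $2^t$. Part (2) then follows from the Oseledets theorem for the Zorich cocycle \cite{Zor96}, since its second exponent is positive for $g\ge2$ \cite{For02}.
\end{proof}

\subsection{Spectral measures}

The measure $\sigma_f$ is defined by $\langle f\circ\Phi_s,f\rangle=\int e(\xi s)\,d\sigma_f(\xi)$. A \emph{dyadic interval of level $n$} is a dyadic subinterval of $I$ of length $2^{-n}$. We denote by $P_n$ the conditional expectation onto these intervals, and put
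\[
f_\xi(x)=\int_0^{\varphi(x)}e(-\xi y)f(x,y)\,dy .
\]

\begin{lemma}\label{lem:reduction}
There are $C,c>0$, depending on $\varphi$ and $p$, with the following property. If $\|f\|_*\le1$, $\xi\in\R$ and $0<r\le1$, then $\|f_\xi\|_{L^2}\le C$, and there is $v\in L^2(I)$ with
\begin{equation}\label{eq:almost}
\|v\|_{L^2}\le1,\qquad \|v\circ T-e(\xi\varphi)v\|_{L^1}\le Cr,
\end{equation}
such that for every $n\ge0$
\begin{equation}\label{eq:reduction}
\sigma_f([\xi-r,\xi+r])^{1/2}\le C\big(|\langle P_nv,f_\xi\rangle|+2^{-cn}+r\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be the spectral projection of $f$ to $[\xi-r,\xi+r]$, normalized by $\|u\|=1$. If the projection vanishes, take $v=0$. The left side of \eqref{eq:reduction} equals $\langle u,f\rangle$. The function $u$ is absolutely continuous along almost every orbit, and $w=\partial_yu-2\pi i\xi u$ has norm at most $2\pi r$. Put $v_0(x)=u(x,0)$. Then
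\begin{equation}\label{eq:trace}
|u(x,y)-e(\xi y)v_0(x)|\le\int_0^y|w(x,y')|\,dy',\qquad 0\le y\le\varphi(x).
\end{equation}
Integrating over $y\le\inf\varphi$ gives $\|v_0\|_{L^2}\le C$. Taking $y=\varphi(x)$ gives $\|v_0\circ T-e(\xi\varphi)v_0\|_{L^1}\le Cr$. Since $\varphi\in L^3$, inequality \eqref{eq:trace} also gives $\langle u,f\rangle=\langle v_0,f_\xi\rangle+O(r)$.

Next, $|f_\xi|\le\varphi$ and $|f_\xi'|\le C\rho^{-p-1}$, uniformly in $\xi$. Treating separately the dyadic intervals within distance $2^{-n/(2p+2)}$ of $S$, we find $\|f_\xi-P_nf_\xi\|_{L^2}\le C2^{-cn}$. It remains to take $v=v_0/C$.
\end{proof}

\section{Obstructions to almost eigenfunctions}

In this section we show that solutions of \eqref{eq:almost} have very small averages on dyadic intervals. We begin with a general criterion, which does not use the form of the roof, and then verify it in two ways.

\subsection{A scale of weak norms}

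\begin{definition}\label{def:obstructed}
Fix a roof $\varphi$ and a frequency $\xi$. A level $n$ is \emph{$(\kappa,D,L)$-obstructed} if to every dyadic interval $J$ of level $n$ one can attach an interval $J'\subset J$, an integer $m$ with $|m|\le L$, and a dyadic interval $\widehat J$ of level $n$, so that:
\begin{itemize}
\item $|J'|\ge|J|/D$, and $T^m$ translates $J'$ into $\widehat J$;
\item no dyadic interval is used as $\widehat J$ more than $D$ times;
\item the function $F=e(\xi\varphi^{(m)})$ has total variation at most $D$ on $J'$;
\item either \emph{(a)} the variance of $F$ on $J'$, for normalized Lebesgue measure, is at least $\kappa^2$, or \emph{(b)} $\widehat J=J$ and $|F-1|\ge\kappa$ on $J'$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:growth}
Let $0<\kappa\le1$, and suppose that $k$ levels in $[n_0,n_1]$ are $(\kappa,D,L)$-obstructed. If $\|v\|_{L^2}\le1$ and $\|v\circ T-e(\xi\varphi)v\|_{L^1}\le\varepsilon$, then
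\[
\|P_{n_0}v\|_{L^2}^2\le\exp(-c\kappa^4k)+Ck\,4^{n_1}L^2\varepsilon^2,
\]
where $c$ and $C$ depend only on $D$.
\end{proposition}

\begin{proof}
Let $v_j=P_jv-P_{j-1}v$, and define
\[
H_n=\sum_{j>n}2^{-(j-n)/2}\|v_j\|^2,\qquad \cE_n=\|P_nv\|^2+H_n .
\]
Then $\cE_n\le\|v\|^2\le1$. Comparing the coefficients of $\|v_j\|^2$ gives
\begin{equation}\label{eq:increment}
\cE_{n+1}=\cE_n+(\sqrt2-1)H_n .
\end{equation}

For a dyadic interval $J$ of level $n$, let $\bar v_J$ be the average of $v$ on $J$, and put
\[
E(J)^2=2^n\sum_{j>n}2^{-(j-n)/2}\|v_j\|_{L^2(J)}^2,\qquad\text{so that}\quad \sum_J2^{-n}E(J)^2=H_n .
\]
Let $\psi$ be a function of bounded variation on $J$. For $j>n$ we have $\int_Jv_j\psi=\int_Jv_j(\psi-P_{j-1}\psi)$, and $\|\psi-P_{j-1}\psi\|_{L^2(J)}\le2^{-(j-1)/2}\Var\psi$. By the Cauchy--Schwarz inequality in $j$,
\begin{equation}\label{eq:test}
\Big|\int_J(v-\bar v_J)\psi\Big|\le C2^{-n}E(J)\Var\psi .
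\end{equation}

Now let $n$ be obstructed, and take $J',m,\widehat J,F$ attached to $J$. Let $z$ be the average of $F$ on $J'$ in case (a), and let $z=1$ in case (b). Put $\psi=\overline{(F-z)}\,\one_{J'}$. Iterating the hypothesis on $v$ gives $\|v\circ T^m-e(\xi\varphi^{(m)})v\|_{L^1}\le L\varepsilon$. Hence
\[
\Big|\int_{T^mJ'}v\cdot(\psi\circ T^{-m})-\int_{J'}v\,F\psi\Big|\le2L\varepsilon .
\]
The test functions $\psi\circ T^{-m}$ and $F\psi$ have variation bounded in terms of $D$. Applying \eqref{eq:test} on $\widehat J$ and on $J$, we obtain
\[
\Big|\bar v_{\widehat J}\int\psi-\bar v_J\int F\psi\Big|\le C2^{-n}\big(E(\widehat J)+E(J)\big)+2L\varepsilon .
\]
In case (a) we have $\int\psi=0$, and in case (b) we have $\bar v_{\widehat J}=\bar v_J$. In both cases the left side equals $|\bar v_J|\int_{J'}|F-z|^2$, which is at least $|\bar v_J|\kappa^22^{-n}/D$. Therefore
\[
\kappa^2|\bar v_J|\le C\big(E(J)+E(\widehat J)+2^nL\varepsilon\big).
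\]
Square this, multiply by $2^{-n}$ and sum over $J$. Since $J\mapsto\widehat J$ is at most $D$-to-one, we get $\kappa^4\|P_nv\|^2\le C(H_n+4^nL^2\varepsilon^2)$. The same bound then holds for $\kappa^4\cE_n$. By \eqref{eq:increment},
\[
(1+c\kappa^4)\,\cE_n\le\cE_{n+1}+C4^nL^2\varepsilon^2 .
\]
At all other levels $\cE_n\le\cE_{n+1}$. Iterating from $n_0$ to $n_1$ proves the claim.
\end{proof}

\subsection{Shear}

\noindent\textbf{Standing assumption.} Until the end of this section, $T$ satisfies Proposition \ref{prop:regular}, $\varphi$ is a logarithmic roof, and $\delta$ is fixed. Constants may depend on $T$, $\varphi$ and $\delta$, but not on $t$ or $\xi$. ``Regular'' means $\delta$-regular, and $t$ is assumed large. We put
\[
\Lambda=\Lambda(t)=1+|A|\,t .
\]

The next lemma is a form of the cancellation estimates of \cite{Ulc07,Ulc11}. Condition (R2) makes its proof short.

\begin{lemma}\label{lem:derivative}
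Let $t$ be regular and $0\le m\le K/\delta$. If $x,\dots,T^{m-1}x\notin S$, then
\begin{equation}\label{eq:derivative}
(\varphi^{(m)})'(x)=\sum_{\substack{0\le i<m\\ \rho(T^ix)<\delta/K}}\varphi'(T^ix)+A\,m\log K+O(K).
\end{equation}
If moreover $\rho(T^ix)\ge\delta/(3K)$ for $0\le i<m$, then
\begin{equation}\label{eq:far}
(\varphi^{(m)})'(x)=A\,m\log K+O(K),\qquad \varphi^{(m)}(x)=O(K).
\end{equation}
\end{lemma}

\begin{proof}
Fix $u\in S$. For $\delta/K\le s\le1-u$, let $N(s)$ be the number of $i<m$ with $\delta/K\le T^ix-u<s$. Applying (R2) to a bounded number of pieces of the orbit gives $N(s)=ms+O((Ks)^\theta)$. Integration by parts yields
\[
\sum_{i:\,T^ix-u\ge\delta/K}\frac1{T^ix-u}=\frac{N(1-u)}{1-u}+\int_{\delta/K}^{1-u}\frac{N(s)}{s^2}\,ds=m\log K+O(K),
\]
because $\theta<1$. The sum to the left of $u$ is estimated in the same way. The same computation shows that $\sum\rho(T^ix)^{-1/2}=O(K)$, where the sum runs over the points with $\rho\ge\delta/K$. By (R1), only a bounded number of points have $\rho<\delta/K$. Now \eqref{eq:derivative} follows from \eqref{eq:roof}. Under the additional hypothesis each of these points contributes $O(K)$. Since $\varphi\le C\rho^{-1/2}$, this gives \eqref{eq:far}.
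\end{proof}

We fix a large integer $t_0$, subject to lower bounds that appear in the next two proofs. We call $t$ \emph{good} if both $t$ and $t-t_0$ are regular, and we write $K'=2^{-t_0}K$.

\begin{proposition}\label{prop:shear}
If $t$ is good and $\xi\ne0$, then the level
\[
n(t,\xi)=\big\lfloor\log_2\big(K\max(1,|\xi|\Lambda)\big)\big\rfloor
\]
is $\big(c\min(1,|\xi|\Lambda),\,C,\,K\big)$-obstructed. The same holds for every roof $\varphi+h$, $h\in\R^{\mathcal A}$, with the same constants.
\end{proposition}

\begin{proof}
Only derivatives of the roof will be used, so $h$ plays no role. Let $m_0=\lfloor\delta K/3\rfloor$. Cut each of $[0,m_0]$ and $[-m_0,0]$ into blocks of length $\lfloor\delta K'\rfloor$, allowing one shorter block in each. Let $\mathcal M$ be the set of endpoints of the blocks. Its cardinality is bounded.

\medskip
\noindent\textbf{Claim.} For every $x\in I$ there are $m_1,m_2\in\mathcal M$ such that, on $U=\{y\in I:|y-x|<\delta/(2K)\}$, the maps $T^{m_1}$ and $T^{m_2}$ are translations and
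\begin{equation}\label{eq:claim}
|(\varphi^{(m_j)})'|\le CK\Lambda\quad(j=1,2),\qquad|(\varphi^{(m_2)}-\varphi^{(m_1)})'|\ge cK\Lambda .
\end{equation}
\medskip

By (R1), the inequality $\rho(T^ix)\ge\delta/K$ holds either for all $0\le i\le m_0$ or for all $-m_0-1\le i<0$. We work with positive times in the first case and with negative times in the second. In the second case $T^{-m_0}x$ is at distance at least $\delta/K$ from $0$ and $1$, because these endpoints are one-sided images of points of $S$. In both cases $U$ follows the orbit of $x$ by translations for $m_0$ steps, at distance at least $\delta/(2K)$ from $S$. The upper bound in \eqref{eq:claim} follows from \eqref{eq:far}.

If $A\neq0$, take $m_1=0$ and $m_2=\pm m_0$. The lower bound then also follows from \eqref{eq:far}.

Let $A=0$, and say $C_u^+>0$; the case $C_u^->0$ is the same. By (R2), the chosen orbit segment visits $(u,u+R/K)$ at some time $i$, where $R\ge1$ does not depend on $t_0$. For $y\in U$ we then have
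\[
\delta/(2K)\le T^iy-u\le2R/K,\qquad\text{so}\quad|\varphi'(T^iy)|\ge C_u^+K/(4R).
\]
Let $[m_1,m_2)$ be the block containing $i$, and require $2R/K<\delta/K'$. By (R1) at time $t-t_0$, the point $T^iy$ is the only point of this block within $\delta/K'$ of $S$. Applying \eqref{eq:derivative} at time $t-t_0$ gives
\[
(\varphi^{(m_2)}-\varphi^{(m_1)})'(y)=\varphi'(T^iy)+O(K'),
\]
with a constant independent of $t_0$. For large $t_0$ the first term dominates, and the Claim is proved.

Let $J$ be a dyadic interval of level $n(t,\xi)$, and apply the Claim to its center. Put $\kappa=\min(1,|\xi|\Lambda)$ and $G_j=\xi\varphi^{(m_j)}$. We have $|J\cap U|\ge\delta|J|/2$, and on this interval
\[
|G_j'|\le C\kappa/|J|,\qquad|G_2'-G_1'|\ge c\kappa/|J| .
\]
After at most two cuts and a further shrinking, we find $J'\subset J\cap U$ with $|J'|\ge|J|/C$ such that each $T^{m_j}J'$ lies in a single dyadic interval of the same level as $J$, and $G_2-G_1$ oscillates by at most $1/4$ on $J'$. As $G_2-G_1$ is monotone on $J'$, the function $e(G_2-G_1)$ has variance at least $c\kappa^2$ there. The standard deviation of a product of unimodular functions is at most the sum of their standard deviations. Hence one of $e(G_1)$, $e(G_2)$ has variance at least $c\kappa^2/4$. We attach the corresponding $m_j$ to $J$, and alternative (a) holds.

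Finally, for each $m\in\mathcal M$ the intervals $T^mJ'$ attached to different $J$ are disjoint and have length at least $|J|/C$. Thus $J\mapsto\widehat J$ has bounded multiplicity.
\end{proof}

\subsection{Closed loops and the toral cocycle}

For regular $t$, let $x_\alpha$ be the center of $I^{(t)}_\alpha$ and $U_\alpha$ its middle third. Define $b_t\in\R^{\mathcal A}$ by $(b_t)_\alpha=\varphi^{(q_\alpha)}(x_\alpha)$. The floors of the tower over $I^{(t)}_\alpha$ contain no point of $S$ in their interior. So the first $q_\alpha$ iterates of $U_\alpha$ satisfy $\rho\ge\delta/(3K)$, and \eqref{eq:far} gives $|b_t|\le CK$. Below, $|\cdot|$ is the supremum norm on $\R^{\mathcal A}$, and $\|\cdot\|_{\Z}$ is the corresponding distance to $\Z^{\mathcal A}$.

\begin{proposition}\label{prop:loops}
There is an integer $t_1$, and for each $\gamma\in(0,1/2)$ there is $\xi_0>0$, with the following property. If $t$ is good and
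\[
|\xi|\Lambda\le\xi_0,\qquad\|\xi(b_t+B_th)\|_{\Z}\ge\gamma,
\]
then the level $t-t_1$ is $(\gamma,C,K/\delta)$-obstructed for the roof $\varphi+h$.
\end{proposition}

\begin{proof}
Require $t_0$ to be so large that $|I^{(t)}|\le d/(\delta K)\le\delta/(2K')$, and put $j_0=\lfloor\delta K'\rfloor-2$. We have $0=Tu$ for some $u\in S$. By (R1) at time $t-t_0$, it follows that $\rho(T^j0)\ge\delta/K'$ for $0\le j\le j_0$. Hence, for these $j$, the map $T^j$ translates $I^{(t)}$ to an interval at distance at least $\delta/(2K')$ from $S$.

Choose $\alpha$ such that the $\alpha$-coordinate of $\xi(b_t+B_th)$ is at distance at least $\gamma$ from $\Z$, and write $q=q_\alpha$. For $y\in U_\alpha$ and $j\le j_0$,
\begin{equation}\label{eq:loop}
\varphi^{(q)}(T^jy)=\varphi^{(q)}(y)+\varphi^{(j)}(T^qy)-\varphi^{(j)}(y).
\end{equation}
Both $y$ and $T^qy$ belong to $I^{(t)}$. By \eqref{eq:far}, the derivatives of $\varphi^{(q)}$ on $U_\alpha$ and of $\varphi^{(j)}$ on $I^{(t)}$ are $O(K\Lambda)$. Thus, on $T^jU_\alpha$, the function $\varphi^{(q)}$ has variation $O(\Lambda)$ and equals $(b_t)_\alpha+O(\Lambda)$. Since $h^{(j)}$ is constant on $I^{(t)}$, identity \eqref{eq:loop} for $h$ shows that $h^{(q)}=(B_th)_\alpha$ on $T^jU_\alpha$. If $\xi_0$ is small, the function $F=e(\xi(\varphi+h)^{(q)})$ therefore has variation at most $1$ and satisfies $|F-1|\ge\gamma$ on $T^jU_\alpha$. Moreover, $T^q$ translates $T^jU_\alpha$ by less than $|I^{(t)}|$.

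Let $J$ be a dyadic interval of level $t-t_1$. If $t_1$ is large, then $|J|\ge6|I^{(t)}|$, and by (R2) the point $T^jx_\alpha$ lies in the middle third of $J$ for some $j\le j_0$. Then $J'=T^jU_\alpha$ and $T^qJ'$ are both contained in $J$, so alternative (b) holds with $m=q$.
\end{proof}

Modulo $\Z^{\mathcal A}$, the sequence $\xi B_th$ is an orbit of the toral Rauzy--Veech cocycle. The shift $\xi b_t$ is not under our control, but it disappears when we subtract two such sequences.

\begin{lemma}\label{lem:EK}
Let $g\ge2$. There is $\nu=\nu(\pi)\in(0,1/4)$ with the following property. Suppose that the good integers have lower density greater than $1-\nu$, and let $\gamma=\delta^2/(32d)$. Then for almost every $h\in H(\pi)$, all large $N$, and all $\xi$ with $2^{-\nu N}\le|\xi|\le1$, at least $\nu N$ good integers $t\le N$ satisfy $\|\xi(b_t+B_th)\|_{\Z}\ge\gamma$.
\end{lemma}

\begin{proof}
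Restrict $h$ to a fixed ball of $H(\pi)$, on which constants may now depend. For regular $t\le N$ we have $|b_t+B_th|\le C2^N$. Suppose that the conclusion fails for $(N,\xi,h)$, and replace $\xi$ by the nearest point of a grid of step $c2^{-N}$. We obtain good integers $s_1<\dots<s_k\le N$, with $k\ge(1-2\nu)N$, such that
\begin{equation}\label{eq:resonant}
\|\xi(b_{s_i}+B_{s_i}h)\|_{\Z}<2\gamma\qquad(1\le i\le k).
\end{equation}
There are at most $C2^N$ choices for the grid point. There are at most $2^{\mathsf H(2\nu)N}$ choices for the set $\{s_i\}$, where $\mathsf H$ is the binary entropy function.

Fix these choices, and fix one solution $h_0$ of \eqref{eq:resonant}. For any solution $h$ there are $p_i\in\Z^{\mathcal A}$ with
\[
|\xi B_{s_i}(h-h_0)-p_i|<4\gamma .
\]
Since $s_1\le2\nu N+1$, there are at most $C2^{2d\nu N}$ possibilities for $p_1$. Let $l=s_{i+1}-s_i$. By \eqref{eq:matrix},
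\[
|p_{i+1}-B_{s_{i+1}}B_{s_i}^{-1}p_i|\le4\gamma(1+d\delta^{-2}2^l)\le2^{l-2}.
\]
So $p_i$ determines $p_{i+1}$ when $l=1$, and in general it leaves at most $4^{d(l-1)}$ possibilities. The numbers $l-1$ add up to at most $2\nu N$. Hence there are at most $C2^{6d\nu N}$ possibilities for $p_k$.

By Proposition \ref{prop:regular}(2), each value of $p_k$ confines $h$ to a set of measure at most $C\xi^{-2}2^{-(1+\chi)s_k}$, and $s_k\ge(1-2\nu)N$. Altogether, the set of $h$ for which the conclusion fails at $N$ has measure at most
\[
C\,2^{N[\,1+\mathsf H(2\nu)+6d\nu+2\nu-(1+\chi)(1-2\nu)\,]} .
\]
The bracket tends to $-\chi$ as $\nu\to0$. For small $\nu$, the Borel--Cantelli lemma finishes the proof.
\end{proof}

\section{Proof of Main Theorem}

By Subsection \ref{sub:smooth}, the Main Theorem follows from the next statement.

\begin{thm}\label{thm:special}
Let $\pi$ be irreducible. For almost every $\lambda$ and every logarithmic roof $\varphi$, the special flow over $T_{\lambda,\pi}$ satisfies \eqref{eq:main1} for all $f$ of zero mean, with $\|f\|_*$ in place of $\|f\|_{C^1}$. If $g\ge2$, then for almost every $h\in H(\pi)$ with $\inf(\varphi+h)>0$, the special flow under $\varphi+h$ satisfies \eqref{eq:main2} in the same sense.
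\end{thm}

\begin{proof}
Let $\nu$ be given by Lemma \ref{lem:EK} if $g\ge2$, and let $\nu=1/8$ otherwise. Choose $\delta$ so that the regular integers have lower density greater than $1-\nu/2$. Whatever the value of $t_0$, the good integers then have lower density greater than $1-\nu$. Assume $\|f\|_*\le1$. It suffices to consider $r=2^{-5N}$ with $N$ large. We take $v$ from Lemma \ref{lem:reduction}.

\medskip
\noindent\textbf{High frequencies.} Since $\partial_yf$ is bounded, $\int\xi^2\,d\sigma_f\le C$. So $\sigma_f([\xi-r,\xi+r])\le C4^{-N}$ when $|\xi|>2^N$. From now on $|\xi|\le2^N$.

\medskip
\noindent\textbf{Frequency zero.} Let $\xi=0$, choose a regular $t\in[N/2,N]$, and let $n=\lfloor(1-\theta)N/4\rfloor$. The function $\psi=P_nf_0$ has zero mean, and the absolute values of its $2^n$ values add up to at most $C2^n$. By (R2), the average $\frac1K\sum_{i<K}\psi\circ T^i$ is bounded by $C2^nK^{\theta-1}$. By \eqref{eq:almost}, $\langle v,\psi\rangle=\langle v,\psi\circ T^i\rangle+O(2^nKr)$ for $i<K$. Hence
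\[
|\langle P_nv,f_0\rangle|=|\langle v,\psi\rangle|\le C2^n(K^{\theta-1}+Kr)\le C2^{-cN}.
\]
By \eqref{eq:reduction}, there is $a_0>0$ such that
\begin{equation}\label{eq:zero}
\sigma_f([-s,s])\le Cs^{a_0}\qquad\text{for all }s>0 .
\end{equation}

\medskip
\noindent\textbf{Arbitrary roofs.} Let $\xi\ne0$. There are at least $N/4$ good integers $t$ in $[N/2,N]$. The corresponding levels $n(t,\xi)$ are distinct and lie in $[N/2,3N]$. By Proposition \ref{prop:shear}, they are $(c\min(1,|\xi|),C,2^N)$-obstructed. Apply Proposition \ref{prop:growth} with $\varepsilon=Cr$. Its error term is at most $CN4^{3N}4^Nr^2\le C2^{-N}$, so
\[
\|P_{\lfloor N/2\rfloor}v\|^2\le\exp\big(-c\min(1,\xi^4)N\big)+C2^{-N}.
\]
Together with \eqref{eq:reduction}, this gives the first bound in \eqref{eq:main1}.

For the second bound, put $s=|\log r|^{-1/8}$. If $|\xi|\le s$, use \eqref{eq:zero} on $[-2s,2s]$. Otherwise the first bound is at most $C\exp(-a|\log r|^{1/2})$.

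\medskip
\noindent\textbf{Perturbed roofs.} Let $g\ge2$, let $h$ satisfy Lemma \ref{lem:EK}, and consider the roof $\varphi+h$. The estimates for high frequencies and for frequency zero apply to it. If $|\xi|<2^{-\nu N}$, then \eqref{eq:zero} gives $\sigma_f([\xi-r,\xi+r])\le C2^{-a_0\nu N}$.

Let $2^{-\nu N}\le|\xi|\le2^N$, and take $\xi_0\le1$ from Proposition \ref{prop:loops} for the value of $\gamma$ in Lemma \ref{lem:EK}. At least $\nu N$ good integers $t\le N$ satisfy one of the conditions
\[
|\xi|\Lambda(t)>\xi_0\qquad\text{or}\qquad\|\xi(b_t+B_th)\|_{\Z}\ge\gamma .
\]
Indeed, this follows from Lemma \ref{lem:EK} if $|\xi|\le1$, and the first condition always holds if $|\xi|>1$. Discard the integers $t<\nu N/2$. Each remaining $t$ produces an obstructed level: by Proposition \ref{prop:shear} if the first condition holds, and by Proposition \ref{prop:loops} otherwise. Each level is produced at most twice.

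We thus have at least $\nu N/4$ levels in $[\nu N/4,3N]$ that are $(\kappa,C,2^N/\delta)$-obstructed, where $\kappa>0$ is now independent of $\xi$. Proposition \ref{prop:growth} gives $\|P_{\lfloor\nu N/4\rfloor}v\|^2\le C2^{-cN}$, and \eqref{eq:reduction} yields \eqref{eq:main2}.
\end{proof}

\begin{proof}[Proof of the Corollary]
We recall the argument of Strichartz and Last \cite{Last}. Write $\langle f\circ\Phi_s,f'\rangle=\int e(\xi s)\psi(\xi)\,d\sigma_f(\xi)$ with $\|\psi\|_{L^2(\sigma_f)}\le\|f'\|_{L^2}$. Majorize $\one_{[0,\tau]}$ by a Gaussian and apply Schur's test:
\begin{align*}
\frac1\tau\int_0^\tau|\langle f\circ\Phi_s,f'\rangle|^2\,ds
&\le C\iint e^{-\pi\tau^2(\xi-\xi')^2}|\psi(\xi)||\psi(\xi')|\,d\sigma_f(\xi)\,d\sigma_f(\xi')\\
&\le C\|f'\|_{L^2}^2\sup_\xi\sigma_f([\xi-\tau^{-1},\xi+\tau^{-1}]).
\end{align*}
This gives the rates. The statements on dimension follow from the mass distribution principle and the density of $C^1$ functions in $L^2$. In case (1), the principle is applied on each set $\{|\xi|\ge1/j\}$, and $\sigma_f(\{0\})=0$.
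\end{proof}

\section{Appendix}

A minimal component of a flow on the torus has a closed transversal, on which the return map is a rotation. We show that the logarithmic rate in the Corollary cannot then be improved, apart from the value of $b$. The corresponding phenomenon for IETs of rotation type was found in \cite{AFS23}.

\begin{proposition}\label{prop:torus}
For almost every rotation $Tx=x+\alpha$ and every logarithmic roof, there are times $\tau_j\to\infty$ and nonzero smooth functions $f_j$ of zero mean such that
\[
\frac1{\tau_j}\int_0^{\tau_j}|\langle f_j\circ\Phi_s,f_j\rangle|^2\,ds\ge c\,\|f_j\|_*^4\,(\log\tau_j)^{-16}.
\]
\end{proposition}

\begin{proof}
For almost every $\alpha$, the sum of the first $n$ partial quotients is $O(n^2)$. Let $L$ be large, and replace $\varphi$ by $0$ on the $L^{-2}$-neighborhood of $S$. The resulting function has variation $O(\log L)$, and its mean differs from $\bar\varphi=\int\varphi$ by $O(L^{-2}\log L)$. By the Denjoy--Koksma inequality, outside a set of $x$ of measure $O(1/L)$,
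\begin{equation}\label{eq:DK}
|\varphi^{(m)}(x)-m\bar\varphi|\le C(\log L)^3\qquad(0\le m\le L).
\end{equation}

Let $k$ be a continued fraction denominator of $\alpha$, and choose $\xi$ with $\xi\bar\varphi\equiv k\alpha\pmod1$ and $|\xi|\le C/k$. Put $u(x,y)=e(kx+\xi y)$ and $\tau=\exp(k^{1/4})$. If the orbit of $(x,y)$ crosses the roof $m$ times in time $s$, then
\[
u(\Phi_s(x,y))=e(\xi s)\,u(x,y)\,e\big(-\xi(\varphi^{(m)}(x)-m\bar\varphi)\big).
\]
For $s\le\tau$ we have $m\le C\tau$. So \eqref{eq:DK} gives $\sup_{0\le s\le\tau}\|u\circ\Phi_s-e(\xi s)u\|_{L^2}\to0$ as $k\to\infty$.

Let $f(x,y)=u(x,y)\psi(y)$, where $\psi\ge0$ is a fixed nonzero smooth function with compact support in $(0,\inf\varphi)$. Then $f$ has zero mean, $\|f\|_*\le Ck$, and $\langle f,u\rangle=\int\psi>0$. For large $k$, the average $\frac1\tau\int_0^\tau e(-\xi s)f\circ\Phi_s\,ds$ has inner product at least $\frac12\int\psi$ with $u$, in absolute value. Its norm is therefore bounded below. The square of this norm is at most $\frac2\tau\int_0^\tau|\langle f\circ\Phi_s,f\rangle|\,ds$. The claim follows from the Cauchy--Schwarz inequality, since $k=(\log\tau)^4$.
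\end{proof}

\begin{thebibliography}{CFKU21}

\bibitem[AF07]{AF07}
A. Avila and G. Forni.
Weak mixing for interval exchange transformations and translation flows.
{\em Ann. of Math. (2)}, 165:637--664, 2007.

\bibitem[AF08]{AF08}
J. S. Athreya and G. Forni.
Deviation of ergodic averages for rational polygonal billiards.
{\em Duke Math. J.}, 144:285--319, 2008.

\bibitem[AFS23]{AFS23}
A. Avila, G. Forni, and P. Safaee.
Quantitative weak mixing for interval exchange transformations.
{\em Geom. Funct. Anal.}, 33:1--56, 2023.

\bibitem[BS18]{BS18}
A. I. Bufetov and B. Solomyak.
The H\"older property for the spectrum of translation flows in genus two.
{\em Israel J. Math.}, 223:205--259, 2018.

\bibitem[BS20]{BS20}
A. I. Bufetov and B. Solomyak.
A spectral cocycle for substitution systems and translation flows.
{\em J. Anal. Math.}, 141:165--205, 2020.

\bibitem[BS21]{BS21}
A. I. Bufetov and B. Solomyak.
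H\"older regularity for the spectrum of translation flows.
{\em J. \'Ec. Polytech., Math.}, 8:279--310, 2021.

\bibitem[CF11]{CF11}
J.-P. Conze and K. Fr\k{a}czek.
Cocycles over interval exchange transformations and multivalued Hamiltonian flows.
{\em Adv. Math.}, 226:4373--4428, 2011.

\bibitem[CFKU21]{CFKU}
J. Chaika, K. Fr\k{a}czek, A. Kanigowski, and C. Ulcigrai.
Singularity of the spectrum for smooth area-preserving flows in genus two and translation surfaces well approximated by cylinders.
{\em Comm. Math. Phys.}, 381:1369--1407, 2021.

\bibitem[FKU25]{FKU}
K. Fr\k{a}czek, A. Kanigowski, and C. Ulcigrai.
Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus.
Preprint, 2025.

\bibitem[FL03]{FL03}
K. Fr\k{a}czek and M. Lema\'nczyk.
On symmetric logarithm and some old examples in smooth ergodic theory.
{\em Fund. Math.}, 180:241--255, 2003.

\bibitem[For02]{For02}
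G. Forni.
Deviation of ergodic averages for area-preserving flows on surfaces of higher genus.
{\em Ann. of Math. (2)}, 155:1--103, 2002.

\bibitem[For22]{For22}
G. Forni.
Twisted translation flows and effective weak mixing.
{\em J. Eur. Math. Soc.}, 24:4225--4276, 2022.

\bibitem[Las96]{Last}
Y. Last.
Quantum dynamics and decompositions of singular continuous spectra.
{\em J. Funct. Anal.}, 142:406--445, 1996.

\bibitem[LL26]{LL26}
M. Lorenzo-Laguno.
Lower bounds on mixing rates for a class of mixing flows on surfaces.
arXiv:2606.26197, 2026.

\bibitem[Rav17]{Rav17}
D. Ravotti.
Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces.
{\em Ann. Henri Poincar\'e}, 18:3815--3861, 2017.

\bibitem[RS23]{RS23}
H. Rajabzadeh and P. Safaee.
Nondegeneracy of the spectrum of the twisted cocycle for interval exchange transformations.
arXiv:2309.05175, 2023.

\bibitem[RS25]{RS25}
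H. Rajabzadeh and P. Safaee.
Twisted cocycle for interval exchange transformations: Invariant structures and Lyapunov spectrum.
arXiv:2501.16824, 2025.

\bibitem[SK92]{SK92}
Ya. G. Sinai and K. M. Khanin.
Mixing for some classes of special flows over rotations of the circle.
{\em Funct. Anal. Appl.}, 26:155--169, 1992.

\bibitem[Ulc07]{Ulc07}
C. Ulcigrai.
Mixing of asymmetric logarithmic suspension flows over interval exchange transformations.
{\em Ergodic Theory Dynam. Systems}, 27:991--1035, 2007.

\bibitem[Ulc09]{Ulc09}
C. Ulcigrai.
Weak mixing for logarithmic flows over interval exchange transformations.
{\em J. Mod. Dyn.}, 3:35--49, 2009.

\bibitem[Ulc11]{Ulc11}
C. Ulcigrai.
Absence of mixing in area-preserving flows on surfaces.
{\em Ann. of Math. (2)}, 173:1743--1778, 2011.

\bibitem[Ulc22]{Ulc22}
C. Ulcigrai.
Dynamics and ``arithmetics'' of higher genus surface flows.
In {\em Proceedings of the International Congress of Mathematicians}, 2022.

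\bibitem[Vee82]{Vee82}
W. A. Veech.
Gauss measures for transformations on the space of interval exchange maps.
{\em Ann. of Math. (2)}, 115:201--242, 1982.

\bibitem[Vee84]{Vee84}
W. A. Veech.
The metric theory of interval exchange transformations I. Generic spectral properties.
{\em Amer. J. Math.}, 106:1331--1359, 1984.

\bibitem[Zor96]{Zor96}
A. Zorich.
Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents.
{\em Ann. Inst. Fourier}, 46:325--370, 1996.

\end{thebibliography}
\end{document}
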